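\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fk}{\mathfrak{k}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{{\rm d}}
\newcommand{\Ad}{{\rm Ad}}
\newcommand{\Abn}{{\rm Abn}}

\title{Critical Values of the Signature Map}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The step-$n$ signature maps paths in $\RR^d$ onto the free nilpotent Lie group. The Sard conjecture in sub-Riemannian geometry predicts that the critical values of this map form a null set. We prove that the opposite happens, already for paths in the plane. For every $d\geq 2$ and all large $n$, the critical values contain a nonempty Zariski open set. In particular, the conjecture fails for Carnot groups of rank two. The proof determines the equations satisfied by the signatures of a family of singular paths with infinitely many pieces.
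\end{abstract}

\section{Introduction}

Let $X:[0,1]\to\RR^d$ be a path with $X(0)=0$ and square-integrable derivative. Each word $I=i_1\cdots i_j$ in the letters $1,\ldots,d$ specifies an iterated integral
\[
\sigma_I(X)\,=\,\int_{0\leq\tau_1\leq\cdots\leq\tau_j\leq 1}\dd X_{i_1}(\tau_1)\cdots\dd X_{i_j}(\tau_j).
\]
The integrals with $j\leq n$ make up the \emph{step-$n$ signature} $\sigma^{\leq n}(X)$. By the Chen--Chow Theorem, the smooth map $\sigma^{\leq n}$ sends the Hilbert space of paths onto the free nilpotent Lie group $\cG^n(\RR^d)$. A path is \emph{singular}, or \emph{abnormal}, if the differential of $\sigma^{\leq n}$ at that path is not surjective. We write $\Abn_{d,n}$ for the set of signatures of singular paths.

In sub-Riemannian geometry, $\cG^n(\RR^d)$ is the free Carnot group of rank $d$ and step $n$, and $\sigma^{\leq n}$ is its endpoint map. The \emph{Sard conjecture} of Zhitomirskii and Montgomery \cite[\S 10.2]{Mon} states that the critical values of an endpoint map have measure zero. Agrachev \cite[Problem III]{Agr} asked whether they can fill the whole manifold. For nilpotent groups, a stronger form of the conjecture places them in a proper algebraic subvariety \cite[Conjecture 10.6.1]{LD}.

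The conjecture holds for Carnot groups of step two \cite{LMOPV}, for rank two and step four, for rank three and step three \cite{BV,LMOPV}, and for filiform groups \cite{BNV}. Rank two is the best understood case. There the conjecture also holds for analytic distributions on threefolds \cite{BFPR} and for metabelian groups \cite{LLNPR}. The free groups of rank two and step at least five are listed as open in \cite{LMOPV}. In the negative direction, Lerario, Rizzi and Tiberio \cite{LRT2} recently built a smooth, non-analytic distribution on $\RR^4$ whose endpoint map has no regular values. Wang and Zelenko \cite{WZ} then gave an equiregular counterexample. Neither example is a Carnot group.

We disprove the conjecture for the free Carnot groups of every rank, starting with rank two.

\begin{theorem}\label{thm:main}
For each $d\geq 2$ there is an integer $n_0(d)$ such that, for all $n\geq n_0(d)$, the set $\Abn_{d,n}$ contains a nonempty Zariski open subset of $\cG^n(\RR^d)$. Hence it is the regular values of the signature map that have measure zero.
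\end{theorem}

\begin{corollary}\label{cor:nil}
There is a compact nilmanifold with an analytic, equiregular, bracket-generating distribution of rank two in which the singular curves from one point reach every point.
\end{corollary}

Our method comes from Am\'endola, Friz and Sturmfels \cite{AFS}. They regard the signatures of a family of paths as a variety and ask for its equations. The shuffle relations make this tractable, since they turn polynomials in iterated integrals into linear forms on higher signature tensors. The families in \cite{AFS} have finitely many parameters, so the classical Sard theorem applies to them; see \cite{LRT1} for larger classes on which it remains valid. We pose the same implicitization problem for the paths that stay on a fixed hypersurface. These paths are singular, and they can branch infinitely often. Their signatures turn out to obey only the obvious linear equations, whose number is bounded independently of $n$. The hypersurface has about $n$ free coefficients, so it can be fitted to a generic point of the group.

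Several ingredients have precedents. Singular curves were related to algebraic varieties by Le Donne, Leonardi, Monti and Vittone \cite{LLMV}. Hakavuori \cite{Hak} prescribed a factor in the equation of such a variety. Making infinitely many choices at decreasing scales is the mechanism of Kupka's example \cite{Kup}. The potential in Section~\ref{sec:relations} is in the spirit of Liv\v{s}ic's theory of cocycles \cite{Liv}.

Here is the plan. Section~\ref{sec:setup} introduces the hypersurfaces and states their implicitization, Theorem~\ref{thm:implicit}. Section~\ref{sec:descent} constructs paths on them. Section~\ref{sec:relations} finds all additive relations among the closed paths. Section~\ref{sec:loops} passes from additive relations to the whole group. Theorem~\ref{thm:main} is deduced in Section~\ref{sec:generic}.

\section{From Hypersurfaces to Singular Paths}\label{sec:setup}

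We abbreviate $\cG=\cG^n(\RR^d)$. The paths we construct have finite length and are given Lipschitz parametrizations.

\subsection{Polynomials and One-Forms}

Let $\cA_j$ be the span of the $\sigma_I$ with $|I|=j$. The shuffle relations make $\cA=\bigoplus_j\cA_j$ a graded ring. For $j\leq n$, the space $\cA_j$ consists of all polynomial functions on $\cG$ that are homogeneous of degree $j$ under dilation of paths \cite[Lemma 4.2 and Theorem 4.10]{AFS}.

A \emph{one-form} is an expression $\nu=\sum_i\zeta_i\,\dd x_i$ with $\zeta_i\in\cA$, where $\dd x_i$ has degree one. To integrate $\nu$ along $X$, we evaluate the $\zeta_i$ on initial segments of $X$. Thus $\int\sigma_I\,\dd x_i=\sigma_{Ii}$. If $\deg\nu\leq n$, the integral depends only on $g=\sigma^{\leq n}(X)$, and we denote it by $\int_g\nu$. Concatenation of paths gives
\begin{equation}\label{eq:chen}
\int_{hg}\nu\,=\,\int_h\nu+\int_g\nu^h,
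\end{equation}
where $\nu^h$ has the coefficients $\zeta_i^h(g)=\zeta_i(hg)$. We write $\Omega_e$ for the space of one-forms of degree at most $e$.

Set $x=x_1$, $y=x_2$ and $\theta=x\,\dd y-y\,\dd x$. The form $\theta$ vanishes along lines through the origin of the plane. For binary forms $P,\chi$ of degrees $a\geq 0$ and $c\geq 1$, with Jacobian $\{P,\chi\}=P_x\chi_y-P_y\chi_x$, Euler's identity gives
\begin{equation}\label{eq:parts}
P\,\dd\chi\,=\,\frac{c}{a+c}\,\dd(P\chi)+\frac{\{P,\chi\}}{a+c}\,\theta .
\end{equation}
In particular, every polynomial one-form on the plane is an exact form plus a multiple of $\theta$.

\subsection{Tracks}

Let $n\geq 22$. Let $m$ be the odd integer with $n-3\leq 2m\leq n$, and put
\[
k=m-8,\qquad N=m+k=2m-8 .
\]
Then $k\geq 3$ is odd, $n-N\leq 11\leq m$, and $n/2\leq N$. Fix binary forms $B_0,B_1$ of degree $N$ and slopes $t_1<\cdots<t_6$. Until the end of Section~\ref{sec:loops} we assume
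\begin{equation}\label{eq:hyp}
B_0(1,0)\,B_0(0,1)\neq 0\qquad\text{and}\qquad t\,B_0(1,t)\neq 0\ \text{ for all } t\in J=[t_1,t_6].
\end{equation}
Given $\eps>0$, we define
\begin{gather*}
\ell=\prod_{i=1}^6(y-t_ix),\qquad u=\eps\int\ell x^k\theta,\qquad v=\eps\int\ell y^k\theta,\\
B=B_0+\eps B_1,\qquad S=B-uy^k+vx^k,\qquad Q=\ell S .
\end{gather*}
These are homogeneous elements of $\cA$. The degree of $u$ and $v$ is $m$, that of $S$ is $N$, and that of $Q$ is $2m-2$.

We call $(x,y,u,v)$ the \emph{state}, and we write $z=(u,v)$. The state solves a differential equation driven by the path. Hence the elements with state zero form a subgroup $\cH\subset\cG$, and $g,g'$ have the same state if and only if $g'g^{-1}\in\cH$.

On closed paths, $u$ and $v$ are additive. They are linearly independent there, by Green's formula for small circles. So there are homogeneous Lie polynomials $Z_u,Z_v$ of degree $m$ in the first two letters such that
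\begin{equation}\label{eq:section}
\kappa(x,y,u,v)=\exp(uZ_u+vZ_v)\exp(xe_1+ye_2)\quad\text{has state }(x,y,u,v).
\end{equation}

A \emph{track} is a path along which $Q$ vanishes identically. Unless another initial state is named, it starts at state zero. A \emph{loop} is a track that starts and ends at state zero. Tracks can be reversed and dilated, and they can be concatenated when their states match.

\begin{example}
Let $d=2$ and drop $u$ and $v$ from the definition of $Q$. Then $Q=\ell B$ defines finitely many lines through the origin, and every track has the signature of a line segment. The two extra integrals allow tracks to cross from one line to another. \hfill$\diamondsuit$
\end{example}

\begin{proposition}\label{prop:singular}
Every track is singular.
\end{proposition}

\begin{proof}
Consider the function of degree $2m\leq n$ on $\cG$ given by
\[
\Lambda=\int Q\theta=\int\ell B\theta-\frac1\eps\int(u\,\dd v-v\,\dd u).
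\]
For a variation $\delta X$ of the path, put $\omega=\delta x\,\dd y-\delta y\,\dd x$. For a binary form $P$ of degree $a$ we have
\[
\delta\int_0^\tau P\theta=(a+2)\int_0^\tau P\omega+P\cdot(x\,\delta y-y\,\delta x)\big|_\tau .
\]
Write $\equiv$ for equality modulo $\delta x(1),\delta y(1),\delta u(1),\delta v(1)$, with coefficients that do not depend on the variation. Then $\delta\int\ell B\theta\equiv 2m\int\ell B\omega$, and
\[
\delta\int(u\,\dd v-v\,\dd u)\;\equiv\;2\int(\delta u\,\dd v-\delta v\,\dd u)\;\equiv\;2\eps m\int\ell\,(uy^k-vx^k)\,\omega .
\]
In the last step, the pointwise terms of $\delta u$ and $\delta v$ cancel because $x^k\dd v=y^k\dd u$. The remaining terms are integrated by parts. Hence $\delta\Lambda\equiv 2m\int Q\omega$, which is zero for a track.

So $\dd\Lambda$ plus some combination of $\dd x,\dd y,\dd u,\dd v$ annihilates the image of the differential. To see that this covector is nonzero, evaluate it on the left-invariant vector field $[Z_u,Z_v]$ of degree $2m$. That field kills $x,y,u,v$. Along the commutator of closed paths with signatures $\exp(Z_u)$ and $\exp(Z_v)$, we have $\int\ell B\theta=0$ and $\int(u\,\dd v-v\,\dd u)=2$. Therefore the field sends $\Lambda$ to the constant $-2/\eps$.
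\end{proof}

Let $E$ be the space of one-forms with coefficients in $\RR[x,y]$ whose restrictions to the six hyperplanes $y=t_ix$ are zero. It contains $\theta$, the forms $\ell\,\dd x_i$, and $\dd\chi$ for every multiple $\chi\in\RR[x,y]$ of $\ell$. At almost every time, a track either has $S=0$ or is tangent to one of these hyperplanes. Hence
\begin{equation}\label{eq:null}
S\eta\ \text{ vanishes almost everywhere along every track, for all }\eta\in E.
\end{equation}
This yields linear equations for the signatures of tracks. The next theorem says that there are no further constraints.

\begin{theorem}\label{thm:implicit}
Assume \eqref{eq:hyp}, and let $\eps>0$ be sufficiently small. A point $g\in\cG$ with $\ell(g)=0$ is the signature of a track if and only if
\begin{equation}\label{eq:equations}
\int_g\zeta S\eta=0\qquad\text{for all }\zeta\in\cA\text{ and }\eta\in E\text{ with }\deg\zeta+\deg\eta\leq n-N.
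\end{equation}
\end{theorem}

\section{Descending to the Origin}\label{sec:descent}

In this section $x_3,\ldots,x_d$ stay constant. We use the slope $t=y/x\in J$ as a parameter, so $\theta=x^2\dd t$. Put
\[
L(t)=\ell(1,t),\qquad b_\eps(t)=B(1,t),\qquad b(t)=B_0(1,t),\qquad p=ut^k-v .
\]
For small $\eps$, the polynomial $b_\eps$ has no zero on $J$. We have $S=x^k(x^mb_\eps-p)$. Since $m$ is odd, real $m$th roots exist, and all fractional powers below are integer powers of them. Each solution of the \emph{linear} differential equation in
\begin{equation}\label{eq:arc}
\frac{\dd z}{\dd t}=\eps\,\frac{L\,p}{b_\eps}\,(1,t^k),\qquad x=(p/b_\eps)^{1/m},\qquad y=tx
\end{equation}
is a track. We call it an \emph{arc}. Segments on the six lines $y=t_ix$ are tracks as well, and $z$ is constant on them.

Along an arc we have $p'=kt^{k-1}u$. As $0\notin J$, the quantity $|p|+|p'|$ is comparable to $|z|$. Also $|p''|=O(|z|)$. It follows that $\int_J|p|^{1/m-1}\dd t=O(|z|^{1/m-1})$. So arcs are absolutely continuous and have length $O(|z|^{1/m})$.

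We combine these pieces into tracks from a state $(0,0,z)$ to another state of that form.
\begin{itemize}
\item The $i$th \emph{full move}, for $i\leq 5$, leaves the origin along the line of slope $t_i$. It follows the arc \eqref{eq:arc} from $t_i$ to $t_{i+1}$, and it returns along the line of slope $t_{i+1}$.
\item The $i$th \emph{half move}, for $i\leq 6$, starts in the same way. It follows the arc until $p=0$, when the arc itself reaches the origin. We use it when $u\neq0$ and $t(z)=(v/u)^{1/k}$ lies in the interior of $J$. For small $\eps$, the zero of $p$ is simple and equals $t(z)+O(\eps)$.
\end{itemize}
Each move replaces $z$ by $z+\eps V(z)+O(\eps^2)$, locally uniformly, where
\begin{equation}\label{eq:V}
V(z)=\int_{t_i}^{t'}\frac{L\,p}{b}\,(1,t^k)\,\dd t .
\end{equation}
Here $z$ is held fixed in the integrand. The upper limit is $t'=t_{i+1}$ for a full move and $t'=t(z)$ for a half move. For full moves, both the move and its vector field $V=V_i$ are linear in $z$.

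\begin{lemma}\label{lem:sl2}
No $V_i$ has a real eigenvector, and the flows of $V_1$ and $V_2$ generate ${\rm SL}_2(\RR)$.
\end{lemma}

\begin{proof}
We have
\[
V_i=\int_{t_i}^{t_{i+1}}\frac Lb\begin{pmatrix}t^k&-1\\ t^{2k}&-t^k\end{pmatrix}\dd t\ \in\ \mathfrak{sl}_2 .
\]
The weight $L/b$ has constant sign on this interval. So $\det(z,V_iz)=\int Lp^2/b\,\dd t$ is nonzero for $z\neq 0$. The ratio of the entries in the first row is, up to sign, an average of $t^k$ over the interval. Therefore $V_1$ and $V_2$ are not proportional. Every two-dimensional subalgebra of $\mathfrak{sl}_2(\RR)$ has a common real eigenvector, so $V_1,V_2$ generate $\mathfrak{sl}_2(\RR)$.
\end{proof}

\begin{proposition}\label{prop:descent}
There is a constant $C$ such that the following holds for small $\eps$. Every $z\neq0$ can be taken to a vector of norm at most $|z|/2$ by at most $C/\eps$ full moves and reversed full moves, through vectors of norm at most $C|z|$. Every state $(0,0,z)$ is the endpoint of a track.
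\end{proposition}

\begin{proof}
By Lemma~\ref{lem:sl2}, each unit vector is sent to a vector of norm less than $1/3$ by some finite product of matrices $\exp(\tau V_i)$. Finitely many such products suffice for the whole unit circle, by compactness. Replace each factor by $\lfloor|\tau|/\eps\rfloor$ copies of the $i$th full move or of its reverse. This changes the products by $O(\eps)$, and the first claim follows by linearity.

Now halve $z$ repeatedly. The $r$th round has length $O(\eps^{-1}2^{-r/m}|z|^{1/m})$. The concatenation of all rounds thus has finite length, and its state tends to zero. Its reverse is the desired track.
\end{proof}

\begin{remark}
The moves preserve area in the $z$-plane, so no single sequence of moves contracts an open set to a point. As in the Euclidean algorithm, the sequence depends on the starting vector. \hfill$\diamondsuit$
\end{remark}

\section{Additive Relations among Loops}\label{sec:relations}

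Fix $j$ with $2\leq j\leq n$, and set $s=j/m$ and $c=j-N$. Let $\Pi$ be the space of homogeneous polynomials of degree $j-2$ in $x,y,u,v$, where $u,v$ have degree $m$. We wish to compute
\[
\mathcal N_\eps=\Bigl\{\varphi\in\Pi\,:\,\int\varphi\,\theta=0\text{ along every loop}\Bigr\}.
\]
Let $\mathcal R_\eps\subset\Pi$ be the span of the following polynomials:
\begin{enumerate}
\item[(a)] $\ell\,(x^k\Theta_u+y^k\Theta_v)$, where $\Theta\in\RR[u,v]$ is a form of ordinary degree $s\in\{1,2\}$;
\item[(b)] $S\rho$, where $\rho$ is a binary form of degree $c-2$;
\item[(c)] $\displaystyle T_\chi=\frac{\{B,\chi\}}{N+c}-\frac{u\{y^k,\chi\}-v\{x^k,\chi\}}{k+c}$, where $\chi$ is a binary form of degree $c$ divisible by $\ell$.
\end{enumerate}
These formulas also make sense for $\eps=0$. In case (a), the form $\varphi\theta$ equals $\eps^{-1}\dd\Theta$. In case (c), equation \eqref{eq:parts} and $x^k\dd v=y^k\dd u$ give
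\begin{equation}\label{eq:T}
S\,\dd\chi=T_\chi\theta+\dd\Bigl(\frac{c}{N+c}B\chi-\frac{c}{k+c}(uy^k-vx^k)\chi\Bigr).
\end{equation}
Together with \eqref{eq:null}, this shows that $\mathcal R_\eps\subseteq\mathcal N_\eps$.

\begin{proposition}\label{prop:relations}
For all sufficiently small $\eps>0$ we have $\mathcal N_\eps=\mathcal R_\eps$.
\end{proposition}

The proof studies the limit $\eps\to 0$. For the next three lemmas, suppose that $\varphi_\eps\in\mathcal N_\eps$ converges to $\varphi\in\Pi$ along some sequence $\eps\to0$. We shall show that $\varphi\in\mathcal R_0$.

\subsection{A Potential}

Straight segments contribute nothing to $\int\varphi_\eps\theta$. So the integral over a move that starts at $z$ converges, locally uniformly, to
\[
\Psi(z)=\int_{t_i}^{t'}x^2\varphi(x,tx,z)\,\dd t,\qquad\text{where } x=(p/b)^{1/m}.
\]
The conventions are those of \eqref{eq:V}. For the $i$th full move we write $\Psi=\Psi_i$.

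\begin{lemma}\label{lem:potential}
There is a continuous function $\Phi$ on $\RR^2\setminus\{0\}$, positively homogeneous of degree $s$, whose derivative along the flow of $V$ equals $\Psi$, for each full move and each half move.
\end{lemma}

\begin{proof}
Let $\Phi_\eps(z)$ be $\eps$ times the integral of $\varphi_\eps\theta$ along a track that ends at $(0,0,z)$. Such a track exists by Proposition~\ref{prop:descent}. The value does not depend on the track, since $\varphi_\eps\in\mathcal N_\eps$. Dilation shows that $\Phi_\eps$ is positively homogeneous of degree $s$. A full move from $z$ contributes $O(|z|^s)$ to the integral, and each halving takes at most $C/\eps$ moves. Hence $|\Phi_\eps(z)|\leq C'|z|^s$, with $C'$ independent of $\eps$.

Repeating a move $\lfloor\tau/\eps\rfloor$ times is Euler's method for the flow $z(\cdot)$ of $V$. Thus the resulting vector $z_\eps(\tau)$ converges to $z(\tau)$, and
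\begin{equation}\label{eq:euler}
\Phi_\eps(z_\eps(\tau))-\Phi_\eps(z)\ \longrightarrow\ \int_0^\tau\Psi(z(\tau'))\,\dd\tau' .
\end{equation}
The convergence is locally uniform as long as the flow stays in the domain of the move. For full moves, negative $\tau$ is covered by reversing.

Given $z_0\neq0$ and $\delta>0$, choose a product of flows of $V_1,V_2$ that maps a neighborhood of $z_0$ into the disc of radius $\delta$. By \eqref{eq:euler}, the functions $\Phi_\eps$ lie within $C'\delta^s+o(1)$ of one fixed continuous function on a neighborhood of $z_0$. Hence they converge uniformly on compact sets to a continuous function $\Phi$. It remains to pass to the limit in \eqref{eq:euler}.
\end{proof}

Write $\varphi=\varphi_0+\varphi_1+\varphi_2$, where $\varphi_e$ has ordinary degree $e$ in $(u,v)$. There are no further terms because $3m>n$. For the $i$th half move and $z=(1,w)$, we have $p=t^k-w$ and
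\begin{equation}\label{eq:half}
\Psi(1,w)=\int_{t_i}^{w^{1/k}}\ \sum_{e=0}^2\,(p/b)^{s-e}\,\varphi_e(1,t,1,w)\,\dd t .
\end{equation}
Note that $s-e>0$ whenever $\varphi_e\neq0$.

\begin{lemma}\label{lem:vanish}
After subtracting a polynomial of type {\rm(a)} from $\varphi$, the integral \eqref{eq:half} vanishes for each $i$ and all $w$ such that $w^{1/k}\in J$ is close to $t_i$.
\end{lemma}

\begin{proof}
Suppose first that $s$ is not an integer. Choose an interval $[t_a,t_{a+1}]$ that does not contain $t_i$. For $z$ near $z_i=(1,t_i^k)$, the function $p$ has no zero on that interval, so $\Psi_a$ is analytic near $z_i$. By Lemma~\ref{lem:sl2}, the map $(r,\tau)\mapsto r\exp(\tau V_a)z_i$ is an analytic chart at $z_i$. In this chart, $\Phi$ equals
\[
r^s\Bigl(\Phi(z_i)+\int_0^\tau\Psi_a(\exp(\tau'V_a)z_i)\,\dd\tau'\Bigr).
\]
So $\Phi$ is analytic near $z_i$.

Put $\delta=w^{1/k}-t_i$, and let $\delta$ have one fixed sign for which $w^{1/k}\in J$. For the half move, $\Psi=\dd\Phi(V)$ is an analytic function of $\delta$ at $\delta=0$. On the other hand, substituting $t=t_i+\delta\tau$ in \eqref{eq:half} shows that $\Psi$ is $|\delta|^s$ times a meromorphic function of $\delta$. Since $s\notin\mathbb Z$, it must vanish.

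Now let $s\in\{1,2\}$. Then each $\Psi_i$ lies in the space $W$ of forms of ordinary degree $s$ in $(u,v)$. By Lemma~\ref{lem:potential}, the class of $\Phi$ modulo $W$ is fixed by the flows of $V_1$ and $V_2$, hence by ${\rm SL}_2(\RR)$. Averaging over rotations gives $\Phi\in\lambda|z|^s+W$ for some $\lambda\in\RR$. If $s=2$, this says that $\Phi\in W$. If $s=1$, then $\lambda(|Mz|-|z|)$ is both even and linear for every $M\in{\rm SL}_2(\RR)$. So $\lambda=0$, and again $\Phi\in W$. Subtracting the polynomial (a) with $\Theta=\Phi$ replaces $\Psi$ by $\Psi-\dd\Phi(V)=0$.
\end{proof}

\subsection{Solving the Integral Equation}

\begin{lemma}\label{lem:abel}
If \eqref{eq:half} vanishes as in Lemma~\ref{lem:vanish}, then $\varphi$ is a sum of polynomials of types {\rm(b)} and {\rm(c)}, taken at $\eps=0$.
\end{lemma}

\begin{proof}
We first show that $\varphi_2=0$. The integrand in \eqref{eq:half} is $(p/b)^{s-2}(\varphi_2+O(p))$. If $\varphi_2(1,t_i,1,t_i^k)$ were nonzero, the integrand would have constant sign for $w$ near $t_i^k$. Hence the polynomial $\varphi_2(1,t,1,t^k)$ vanishes at $t_1,\ldots,t_6$, which all have the same sign. The degree of $\varphi_2$ in $(x,y)$ is $j-2-2m\leq1$. So its coefficients appear in this polynomial at the distinct exponents $0,1,k,k+1,2k,2k+1$. By Descartes' rule of signs, they are all zero.

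Now set $x=1$, $y=t$, and write $\varphi_1=u\alpha(t)+v\beta(t)$. We have
\begin{equation}\label{eq:degrees}
\deg\alpha,\ \deg\beta\leq c+k-2,\qquad\deg\varphi_0\leq N+c-2 .
\end{equation}
Since $w=t^k-p$, the integrand in \eqref{eq:half} equals $p^{s-1}A+p^sD'$, where
\[
A=b^{1-s}(\alpha+t^k\beta),\qquad D(t)=\int_{t_i}^t\bigl(b^{-s}\varphi_0-b^{1-s}\beta\bigr).
\]
Integration by parts turns our hypothesis into
\[
\int_{t_i}^{w^{1/k}}p^{s-1}\bigl(A-skt^{k-1}D\bigr)\,\dd t=0 .
\]
A nonzero analytic function has constant sign just to one side of $t_i$. Therefore $A=skt^{k-1}D$. In terms of the Laurent polynomial
\begin{equation}\label{eq:xi}
\xi=\frac{\alpha+t^k\beta}{sk\,t^{k-1}},
\end{equation}
this reads $D=b^{1-s}\xi$. We conclude that $\xi(t_i)=0$ for every $i$. Differentiating gives
\begin{equation}\label{eq:ode}
\varphi_0=b\,(\xi'+\beta)+(1-s)\,b'\xi .
\end{equation}

We claim that $\xi$ is zero or a polynomial of degree at most $c$. By \eqref{eq:hyp}, $b(0)\neq0$ and $\deg b=N$. If $\xi$ had a pole at $0$, then no other term in \eqref{eq:ode} could cancel the pole of $b\xi'$. So $\xi$ is a polynomial. Suppose that it has degree $r>c$ and leading coefficient $\xi_r$. By \eqref{eq:degrees} and \eqref{eq:xi}, the leading term of $\beta$ is $sk\,\xi_rt^{r-1}$. The coefficient of $t^{N+r-1}$ on the right of \eqref{eq:ode} is then a nonzero multiple of
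\[
r+sk+(1-s)N\,=\,r+N-sm\,=\,r-c\,\neq\,0 .
\]
This contradicts \eqref{eq:degrees}, and the claim follows.

If $\xi\neq0$, its homogenization $\chi$ of degree $c$ is divisible by $\ell$. For $P$ of degree $a$, the Jacobian $\{P,\chi\}$ dehomogenizes to $aP\chi'-cP'\chi$. Using this, one checks that $T_\chi$ satisfies \eqref{eq:ode} at $\eps=0$, and that its Laurent polynomial \eqref{eq:xi} is
\[
\frac{cm}{(N+c)(k+c)}\,\xi .
\]
After subtracting a multiple of $T_\chi$, we may therefore assume $\xi=0$. Then $\alpha=-t^k\beta$ and $\varphi_0=b\beta$. Moreover $\deg\beta\leq c-2$ by \eqref{eq:degrees}. Hence $\varphi=\beta\cdot(b-ut^k+v)$, which is of type (b).
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:relations}]
By Lemmas~\ref{lem:vanish} and~\ref{lem:abel}, every limit of the subspaces $\mathcal N_\eps$ in a Grassmannian is contained in $\mathcal R_0$. So $\dim\mathcal N_\eps\leq\dim\mathcal R_0$ for small $\eps$. The space $\mathcal R_\eps$ is the image of a linear map that depends continuously on $\eps$. So $\dim\mathcal R_0\leq\dim\mathcal R_\eps$ for small $\eps$. Since $\mathcal R_\eps\subseteq\mathcal N_\eps$, equality holds.
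\end{proof}

\section{The Variety of Loops}\label{sec:loops}

Fix $\eps$ so small that Propositions~\ref{prop:descent} and~\ref{prop:relations} hold for all $j\leq n$. The signatures of loops form a subgroup $\cK$ of $\cH$. Both groups are stable under dilations, so they are arcwise connected. By Yamabe's theorem \cite{Yam}, an arcwise connected subgroup of a Lie group is a Lie subgroup. Since $\cG$ is nilpotent and simply connected, we have $\cK=\exp\fk$ and $\cH=\exp\fh$ for graded Lie subalgebras $\fk\subseteq\fh$.

\begin{lemma}\label{lem:characters}
Let $\gamma:\cH\to\RR$ be a homomorphism that is homogeneous of degree $j\leq n$ and vanishes on $\cK$. Then $\gamma(h)=\int_hS\eta$ for some homogeneous $\eta\in E$ of degree $j-N$.
\end{lemma}

\begin{proof}
Let $\pi(g)$ denote the state of $g$. Using \eqref{eq:section}, extend $\gamma$ to $\cG$ by
\[
\tilde\gamma(g)=\gamma\bigl(g\cdot\kappa(\pi(g))^{-1}\bigr).
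\]
This is a homogeneous polynomial, and $\tilde\gamma(hg)=\gamma(h)+\tilde\gamma(g)$ for $h\in\cH$. Its derivatives along the left-invariant fields $e_i$ are invariant under left translation by $\cH$. They are therefore polynomials $\psi_i$ in the state, and $\tilde\gamma=\int\sum_i\psi_i\,\dd x_i$.

Consider the planar part $\psi_1\dd x+\psi_2\dd y$. Its integral vanishes on all loops. Indeed, freezing $x_3,\ldots,x_d$ turns a loop into a loop with the same states. By \eqref{eq:parts}, and since $\dd u,\dd v$ are multiples of $\theta$, the planar part equals $\varphi\theta$ plus the differential of a polynomial in the state. Such differentials integrate to zero on $\cH$. By Proposition~\ref{prop:relations} and \eqref{eq:T}, the planar part has the same integrals on $\cH$ as a form $S(\rho\theta+\dd\chi)$ with $\ell\mid\chi$.

Now let $i\geq3$. Follow any track, take a unit step in direction $e_i$, and retrace the track. This is a loop, and $\gamma$ evaluates on it to $\psi_i$ at the turning state. So $\psi_i$ vanishes at every state reached by a track. By Section~\ref{sec:descent}, these include all states with $\ell=0$. They also include all states with $S=0$, $x\neq0$ and $y/x\in J$. The polynomial $S$ is irreducible, being linear in $u,v$ with coprime coefficients. Hence $\ell S$ divides $\psi_i$. The quotient has degree at most $4<m$, so it lies in $\RR[x,y]$. Thus $\psi_i\,\dd x_i\in S\cdot E$.
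\end{proof}

\begin{proposition}\label{prop:loops}
The group $\cK$ consists of all $h\in\cH$ that satisfy the equations \eqref{eq:equations}.
\end{proposition}

\begin{proof}
Let $\mathcal V$ be the set of solutions in $\cH$. It contains $\cK$ by \eqref{eq:null}. The forms $S\eta$ are invariant under left translation by $\cH$, so \eqref{eq:chen} shows that $\mathcal V$ is a subgroup. It is stable under dilations and hence connected. Its Lie algebra is annihilated by the linear forms $\int\zeta S\eta$ on the tensor algebra. It thus suffices to show that each $Z\in\fh$ annihilated by these linear forms lies in $\fk$.

By Lemma~\ref{lem:characters}, the annihilator of $\fk+[\fh,\fh]$ in $\fh^*$ has a homogeneous basis $\gamma_a=\int S\eta_a$, with degrees $n_a>N$. Choose homogeneous $Z_a\in\fh$ dual to this basis. Induction on the degree shows that $\fh$ and $\fk$ agree in all degrees up to $N$. Every bracket of total degree at most $n$ has a factor of degree at most $n/2\leq N$. Hence $[\fh,\fh]=[\fk,\fh]$. A second induction on the degree gives
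\[
\fh=\fk+\sum_a{\rm span}\{\Ad_gZ_a:g\in\cK\}.
\]
Accordingly, write $Z=Z_0+\sum_{a,i}w_{ai}\Ad_{g_i}Z_a$ with $Z_0\in\fk$ and $g_i\in\cK$. Let $U_a$ be the linear combination $\sum_iw_{ai}g_i$ in the tensor algebra, truncated at level $n-n_a$. The vector $\Ad_gZ_a$ is a polynomial in $g$ of degree at most $n-n_a$. By the shuffle relations, it is a linear function of that truncation of $g$. So the terms with index $a$ sum to zero whenever $U_a=0$.

Suppose that some $U_a$ is nonzero. Among these indices choose $a'$ with $n_{a'}$ maximal. Pick $\zeta\in\cA$ of degree at most $n-n_{a'}$ with $\langle\zeta,U_{a'}\rangle\neq0$, and put $\Xi=\int\zeta S\eta_{a'}$. For $g\in\cK$ and $h\in\cH$, equations \eqref{eq:chen} and \eqref{eq:null} give $\Xi(ghg^{-1})=\int_h\zeta^gS\eta_{a'}$. Differentiating at $h=1$, we find
\[
\langle\Xi,\Ad_gZ_a\rangle=\Bigl\langle\int\zeta^gS\eta_{a'},\,Z_a\Bigr\rangle .
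\]
This is zero if $n_a<n_{a'}$. If $n_a=n_{a'}$, only the constant term $\zeta(g)$ of $\zeta^g$ contributes, and the value is $\zeta(g)\,\gamma_{a'}(Z_a)$. The terms with $n_a>n_{a'}$ sum to zero, and $\Xi$ annihilates $Z_0$. Therefore
\[
\langle\Xi,Z\rangle=\langle\zeta,U_{a'}\rangle\neq0,
\]
contrary to our assumption. So all $U_a$ vanish, and $Z=Z_0\in\fk$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:implicit}]
The equations are necessary by \eqref{eq:null}. Conversely, let $g$ satisfy them, with $\ell(g)=0$. By Proposition~\ref{prop:descent}, some track reaches $(0,0,u(g),v(g))$. Extend it along one of the six lines to the state of $g$, and let $g'$ be the signature of the result. Then $h=gg'^{-1}$ lies in $\cH$. By \eqref{eq:chen} and \eqref{eq:null},
\[
0=\int_g\zeta S\eta=\int_h\zeta S\eta+\int_{g'}\zeta^hS\eta=\int_h\zeta S\eta .
\]
Proposition~\ref{prop:loops} shows that $h$ is the signature of a loop. Hence $g=hg'$ is the signature of a track.
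\end{proof}

\section{Generic Signatures Are Singular}\label{sec:generic}

We now reverse the roles. The point $g$ is given, and we solve \eqref{eq:equations} for the hypersurface. Consider the linear map on binary forms of degree $N$ defined by
\[
\mu_g:\ \RR[x,y]_N\to\Omega_{n-N}^*\oplus\RR^3,\qquad
P\mapsto\Bigl(\eta\mapsto\int_gP\eta,\ \ P(1,0),\ P(0,1),\ P(x(g),y(g))\Bigr).
\]
Its matrix entries are polynomials in $g$. Since $n-N\leq11$, the dimension of its target is bounded in terms of $d$ alone.

\begin{lemma}\label{lem:generic}
For $n\geq n_0(d)$, the map $\mu_g$ is surjective for all $g$ in a nonempty Zariski open subset of $\cG$.
\end{lemma}

\begin{proof}
It suffices to find one such $g$. We take the signature of a polynomial path.

The group $\cG^{11}(\RR^d)$ spans the truncated tensor algebra, because its span is a subalgebra containing all $\exp(\tau e_i)$. So there is a path whose initial segments have signatures spanning that algebra. This property survives approximation by a polynomial path $X$ of some degree $\delta\geq2$. It says that $\eta(\dot X)$ is a nonzero polynomial in $\tau$ for every nonzero $\eta\in\Omega_{11}$. That is a Zariski open condition on the coefficients of $X$. We may therefore take $X$ to be close to $(\tau,\tau+\tau^2,0,\ldots,0)$. Then $x>0$ on $(0,1]$, and the slope $t(\tau)=y/x$ is positive and strictly increasing. The degree $\delta$ and the path $X$ depend only on $d$.

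Set $n_0(d)=11\delta+13$, so that $N\geq11\delta+2$. Let $g=\sigma^{\leq n}(X)$. For nonzero $\eta\in\Omega_{n-N}$, the polynomial $\eta(\dot X)$ changes sign at $r<11\delta$ points $\tau_1,\ldots,\tau_r$ of $(0,1)$. Put
\[
P=x^{N-2-r}\,y\,\bigl(t(1)x-y\bigr)\prod_{i=1}^r\bigl(y-t(\tau_i)x\bigr).
\]
Then $P(X)\,\eta(\dot X)$ does not change sign, so $\int_gP\eta\neq0$. Also, $P$ vanishes at the three points $(1,0)$, $(0,1)$ and $(x(g),y(g))$. Hence the forms that vanish at these points map onto $\Omega_{n-N}^*$. The three points are pairwise non-proportional, so $\mu_g$ is surjective.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $g$ be a point for which $\mu_g$ is surjective. Then $x(g)y(g)\neq0$. Choose $B_0$ with $\mu_g(B_0)=(0,1,1,1)$. Choose six slopes, one equal to $y(g)/x(g)$ and the others so close to it that \eqref{eq:hyp} holds. Then $\ell(g)=0$.

The slopes determine $u_1=\int\ell x^k\theta$ and $v_1=\int\ell y^k\theta$. By surjectivity, there is a binary form $B_1$ of degree $N$ with
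\[
\int_gB_1\eta=\int_g(u_1y^k-v_1x^k)\,\eta\qquad\text{for all }\eta\in\Omega_{n-N}.
\]
For every $\eps>0$, the polynomial $S=B_0+\eps(B_1-u_1y^k+v_1x^k)$ now satisfies $\int_gS\eta=0$ for all $\eta\in\Omega_{n-N}$. This includes the equations \eqref{eq:equations}. For small $\eps$, Theorem~\ref{thm:implicit} provides a track with signature $g$. That track is singular by Proposition~\ref{prop:singular}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:nil}]
Let $d=2$ and $n\geq n_0(2)$. The group $\cG$ has rational structure constants, so it contains a cocompact lattice $\Gamma$. Every such lattice is Zariski dense \cite[Chapter II]{Rag}. The left-invariant distribution spanned by $e_1,e_2$ descends to $\Gamma\backslash\cG$. The quotient map is a local diffeomorphism, so it sends singular curves to singular curves. Each coset $\Gamma g$ is Zariski dense, so it meets the open set in Theorem~\ref{thm:main}.
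\end{proof}

\begin{remark}
Three questions are left open. Our bound $n_0(2)$ is large, and we do not know the first step at which the Sard property fails in the plane. We do not know whether $\Abn_{d,n}$ is the entire group for large $n$. Finally, our tracks are not chosen to minimize length, and we make no claim about the minimizing Sard conjecture. \hfill$\diamondsuit$
\end{remark}

\end{document}
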